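# The Grothendieck–Serre conjecture over ramified regular local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grothendieck–Serre conjecture: over any regular local ring, every generically trivial torsor under a reductive group scheme is trivial. The unramified case is a recent theorem of Liu. We reduce to it by showing that the torsor is pulled back from a generically trivial torsor on a scheme smooth over $\mathbb Z$. This property holds on the Riemann–Zariski space and descends along derived blow-ups of codimension two. We connect the Riemann–Zariski space to the ring by a transfinite sequence of blow-ups, which are governed by key polynomials and by approximate Taylor expansions on ramified rings. No resolution of singularities is used.

**Résumé.** Nous démontrons la conjecture de Grothendieck–Serre pour tout anneau local régulier, en ramenant le cas ramifié au théorème de Liu.

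## 1. Introduction

**1.1. Torsors and regularity.** Over a singular local ring, a torsor under a reductive group scheme may be generically trivial without being trivial. Serre [Ser58] and Grothendieck [Gro58] predicted that regularity excludes this. Our main result, Theorem 6.1, confirms their conjecture: for every regular local ring $R$ and every reductive $R$-group scheme $G$,
$$\ker\big(H^1(R,G)\to H^1(\operatorname{Frac}R,G)\big)=\{*\}.$$
The same holds for regular semilocal domains essentially of finite type over $\mathbb Z$.

**1.2. Earlier work.** The conjecture is known for tori [CTS87], in dimension one [Nis84, Guo22], and for rings containing a field [FP15, Pan20]. For unramified rings of mixed characteristic it was proved for quasi-split groups [Čes22a], for totally isotropic groups [ČF23], for constant groups [GL23b], and finally for all groups by Liu [Liu26]. Guo and Liu [GL23a] extended the quasi-split case to smooth algebras over one-dimensional Prüfer rings. Their paper is our starting point, and much of our argument takes place on models that are valuative in some directions and smooth in the others.

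The geometric proofs just cited fibre a smooth scheme into curves. A *ramified* regular local ring, whose residue characteristic $p$ lies in $\mathfrak m^2$, has no such presentation in general. For these rings the conjecture was known only for special groups or in low dimension. Recent examples are the groups $\mathrm{SO}(q)$ when $2$ is invertible [Tur26] and quasi-split groups in dimension two [Guo26].

**1.3. Basic setup I.** Let $S$ be a semilocal ring of a smooth $\mathbb Z$-algebra, $G$ a reductive $S$-group scheme, and $E$ a $G$-torsor. A *smooth hull* of a (derived) $S$-scheme $Y$ is an $S$-morphism $Y\to U$, where $U$ is smooth and quasi-projective over $S$ and $E$ is trivial over a dense open of $U$. By Liu's theorem, $E$ is trivial on any semilocal scheme that has a smooth hull.

**1.4. Descent of smooth hulls.** Proposition 2.3 shows that smooth hulls descend along derived blow-ups of codimension two, with no condition on the singularities of the base. The proof uses Quillen's dilation trick [Qui76] and a scheme of jets along a moving divisor, similar to the one in [Dri02].

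**1.5. Basic setup II.** In addition, let $R$ be a quotient of $S$ that is a regular domain, with spectrum $X$ and fraction field $K$. If $E_K$ is trivial, then some blow-up of $X$ has a smooth hull. Our task is to descend it to $X$.

**1.6. Taylor expansions over ramified rings.** A ramified ring has too few derivations. Nevertheless, its elements have Taylor expansions on polydiscs around a valuation, up to a fixed *relative* error (Proposition 3.3). We obtain them by deforming the valuation ring together with the point. The error does not accumulate as the polydiscs shrink (Lemma 3.6).

**1.7. Key polynomials in place of principalization.** We shrink these polydiscs in one direction at a time. Each step blows up a divisor together with an element of least degree among those whose Gauss value can still grow. This is a version in several variables of the key polynomials of MacLane and Vaquié [Mac36, Vaq07]. The use of Hasse derivatives follows [Gir75, NS18]. The process need not be finite, and its stages are not Noetherian. Since the existence of a smooth hull is detected at a finite level, Zorn's lemma replaces termination (Theorem 5.1).

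**1.8. Results that we quote.**

- **Theorem A** (main theorem of [Liu26]). Over a Noetherian semilocal ring that is flat and geometrically regular over a Dedekind ring, every generically trivial torsor under a reductive group scheme is trivial.
- **Theorem B** [Pop19]. Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$.
- **Theorem C** [Nat26, Theorem 1.2]. An isotrivial reductive group scheme is a fibrewise dense open of a smooth projective scheme to which its left and right translations extend.
- **Theorem D** [GR03, Theorem 6.5.8]. For an extension of valuation rings $V\subset W$, the module $H_1(L_{W/V})$ is torsion-free, and $H_i(L_{W/V})=0$ for $i>1$.

**1.9. Notations and conventions.** Valuations are additive. The symbols $\partial^\alpha$ denote Hasse derivatives. We put $\mathcal A^k=[\mathbb A^k/\mathbb G_m^k]$. For derived blow-ups and dilatations we follow [KR18]. A rational section of an affine scheme over a regular base is undefined exactly along a divisor, its *polar divisor*.

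## 2. Descent of smooth hulls

We work in Basic setup I and begin with two moving lemmas.

**Lemma 2.1.** *Let $U$ be a smooth quasi-projective $S$-scheme on which $E$ is generically trivial. Then $E$ has a rational section on $\mathbb A^1_U$ whose polar divisor contains no fibre of $\mathbb A^1_U\to U$.*

*Proof.* Assume $U$ connected. Let $s$ be a rational section on some $V=\mathbb A^N_U$, with polar divisor $\Delta$. Call $x\in U$ *bad* if $\Delta$ contains the fibre over $x$. The bad points form a closed set. If it is empty, the substitution $t_i=t^{n^i}$ with $n\gg0$ proves the lemma. By Noetherian induction, it suffices to remove one bad point $x$ without creating others.

Let $\xi$ be the generic point of the fibre over $x$, and let $f\in\mathcal O_{V,\xi}$ define $\Delta$. The conic
$$Q=\operatorname{Spec}\mathcal O_{V,\xi}[\tau,y]/(\tau(1-\tau)-fy)$$
is smooth over $\mathcal O_{V,\xi}$. Its divisor $\{f=0\}$ is the disjoint union of the $Q_i=\{f=0,\tau=i\}$ for $i=0,1$. Use $s$ to glue the trivial torsor on $Q\setminus Q_1$ to $E$ on $Q\setminus Q_0$. By Theorem A, the result is trivial over the semilocal ring at the two points $q_i=(\xi,\tau=i,y=0)$. So there is a rational map $g(\tau)$ to $G$ such that $g$ is regular at $q_0$ and $sg$ is regular at $q_1$. Multiplying on the right by $g(0)^{-1}\in G(\mathcal O_{V,\xi})$, we arrange that $g(0)=1$.

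The polar divisor of $g$ on $V\times\mathbb A^1$ meets $\{\tau=0\}$ in a divisor whose components through $\xi$ lie in $\Delta$. Let $\Delta'$ be the union of its other components. Take $n\gg0$ and a line bundle $\mathcal L$ on $V$ such that $\mathcal L(-n\Delta')$ and $\mathcal L(-2\Delta)$ are globally generated. Let $a$ and $b$ be linear combinations of generating sections of these two sheaves, with new variables as coefficients. Put
$$s'=s\cdot g(\tau),\qquad \tau=a/(a+b).$$

At the generic point of the fibre over $x$, the section $a$ is a unit and $f^2\mid b$. This point therefore maps to $q_1$, and $s'$ is regular there.

At the generic point of the fibre over a point that is not bad, $s$ is regular and $b$ is a unit. If $\Delta'$ does not contain this fibre, then $\tau$ has transcendental residue and $g(\tau)$ is regular. Otherwise $\tau\in(f'^n)$, where $f'$ defines $\Delta'$. The coordinates of $g$ differ from those of $1$ by fractions $\tau P(\tau)/P'(\tau)$, where $P'(0)$ divides a fixed power of $f'$. So $g(\tau)$ is again regular. ∎

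**Lemma 2.2.** *Consider a family of integral curves in the geometric closed fibres of $\mathbb P^n_S$, parametrized by an $S$-scheme of finite type.*

(i) *If a closed subscheme $Z$ contains none of the curves, then some form vanishes on $Z$ and on none of the curves.*

(ii) *If a form $Q$ vanishes on none of the curves, then some form $P$ is nonzero on each curve and has a zero on it outside $\{Q=0\}$.*

*Proof.* For a single curve, the forms of degree $e$ that fail the condition have codimension tending uniformly to infinity with $e$. So for large $e$ a general form works over a large finite extension of each residue field. Lift such forms to a finite free $S$-algebra and take the norm. ∎

**Proposition 2.3.** *Let $Y$ be a projective derived $S$-scheme with bounded coherent structure sheaf. Let $\pi\colon Y'\to Y$ be the derived base change of the blow-up of the origin along a morphism $Y\to\mathcal A^2$. If $Y'$ has a smooth hull, then so does $Y$.*

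*Proof.* We may assume that $Y$ is connected and that the centre is nonempty. The fibres of $\pi$ are points and projective lines, and $R\pi_*\mathcal O_{Y'}=\mathcal O_Y$. Let $\phi\colon Y'\to U$ be a smooth hull.

**Step 1: moving the polar divisor.** Embed $Y'$ in $\mathbb P^n_S$. Lemma 2.2 gives a ratio of forms $t$ that is nonconstant on each line $C$ contracted by $\pi$ in the closed fibres. Substitute $t^N$ into the section of Lemma 2.1. The equation of its polar divisor has coefficients of bounded degree on the curves $C$, while $t^N$ has a pole of order at least $N$. So for $N\gg0$ the equation does not vanish on any $C$.

After replacing $U$ by $U\times\mathbb P^n$, we thus have a rational section $s$ whose polar divisor $\Delta$ contains no $\phi(C)$. The rational automorphism $s(u_2)s(u_1)^{-1}$ of $E$ over $U\times_SU$ is the identity along the diagonal. Give $\Delta$ such high multiplicities that
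$$\text{the coordinates of }s(u_2)s(u_1)^{-1}\text{ differ from those of }1\text{ by sections of }\mathcal I_{\rm diag}(\Delta_1+\Delta_2).\tag{2.3.1}$$

**Step 2: extending to the ambient ruled scheme.** Write the two line bundles on $Y$ as differences of globally generated ones. This factors $Y\to\mathcal A^2$ through a quasi-projective $S$-scheme $B$ that is smooth over $\mathcal A^2$. The blow-up $B'$ is a divisor in a $\mathbb P^1$-bundle $\mathbb P\to B$, and $Y'$ is its derived pullback to $\mathbb P_Y$.

Embed $U$ in a projective space, and let $\mathcal L$ be ample on $\mathbb P_Y$. For $n\gg0$, the sheaf $\mathcal L^n\otimes\phi^*\mathcal O(-1)$ is globally generated on $Y'$. After replacing $U$ by its Segre product with a projective space, we may assume that $U\subset\mathbb P^N$ and $\phi^*\mathcal O(1)=\mathcal L^n|_{Y'}$. By Serre vanishing, the coordinates of $\phi$ extend to $\mathbb P_Y$. Adding coordinates that vanish on $Y'$, we get an extension $\tilde\phi\colon\mathbb P_Y\to\mathbb P^N$.

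Remove $(\overline U\setminus U)\times B'$ from $\mathbb P^N\times\mathbb P$, and let $\mathcal V$ be the dilatation along $U\times B'$ with respect to the divisor $B'$. Then $\mathcal V$ is smooth and quasi-projective over $\mathbb P$, the restriction $\mathcal V|_{B'}$ maps to $U$, and $\tilde\phi$ lifts to a section of $\mathcal V$ over $\mathbb P_Y$.

By Lemma 2.2 (i), there is a hypersurface $\tilde\Delta=\{h=0\}$ in $\mathbb P^N\times\mathbb P$ that contains $\Delta\times B'$ and the image of no fibre of $\mathbb P_Y\to Y$. So $\tilde\phi^{-1}\tilde\Delta$ is finite flat over $Y$, say of degree $e$.

**Step 3: the scheme of jets.** Let $W$ be the $B$-scheme of pairs $(Z,\psi)$, where $Z=\{z=0\}\subset\mathbb P$ is a relative divisor of degree $e$ and $\psi$ is a section of $\mathcal V$ over $2Z$ with $\psi^{-1}\tilde\Delta=Z$.

Without the last condition, this is a Weil restriction over a projective bundle, so it is smooth and quasi-projective. The last condition says that $\psi^*h$ vanishes on $Z$ and that $u=\psi^*h/z$ is a unit on $Z$. These are $e$ equations, and moving $z$ by $\delta z$ changes them by $-u\,\delta z$. So they are transversal. Hence $W$ is smooth over $B$, and $\tilde\phi$ defines a morphism $Y\to W$. We keep only the component of $W$ that receives $Y$.

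**Step 4: a torsor on the blow-up of $W$.** Put $W'=W\times_BB'$. The universal $Z$ cuts out a Cartier divisor $Z'$ on $W'$. Dilate $\mathcal V\times_{\mathbb P}W'$ along the section $\psi$ over $2Z'$, and let $\mathcal U$ be the open subscheme where $h/z$ is invertible. It is smooth over $W'$, and $\tilde\phi$ defines $Y'\to\mathcal U$. Shrinking $W$ around the image of $Y$, we may assume that $\mathcal U\to W'$ is surjective.

On $\mathcal U\times_{W'}\mathcal U$, the two maps to $U$ agree modulo $z^2$, and both pull $\Delta$ back to a divisor bounded by $Z'$. By (2.3.1), the cocycle $s(u_2)s(u_1)^{-1}$ is regular. It descends $E_{\mathcal U}$ to a $G$-torsor $\mathcal F$ on $W'$. The section $s$ descends as well, so $\mathcal F$ is generically trivial. By construction, $\mathcal F_{Y'}\simeq E_{Y'}$.

**Step 5: rigidity.** The torsor $\mathcal F$ is trivial on the geometric fibres of $W'\to W$ over the image of $Y$. The obstructions to deforming such a trivialization lie in $H^1$ of globally generated sheaves on $\mathbb P^1$, so they vanish. By formal existence and Artin approximation, after shrinking $W$ the torsor $\mathcal F$ is trivial étale locally on $W$.

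Therefore $\mathcal F$ is the pullback of a generically trivial torsor $E'$ on $W$. Since $R\pi_*\mathcal O_{Y'}=\mathcal O_Y$, the isomorphism $E'_{Y'}\simeq E_{Y'}$ descends to $Y$. Thus $Y\to\underline{\rm Isom}_W(E',E)$ is a smooth hull. ∎

**Corollary 2.4.** *For $Y$ as above, a morphism $Y\to\mathcal A^k$, and a nonzero monomial ideal $I$, if $Y\times^L_{\mathcal A^k}\mathrm{Bl}_I\,\mathcal A^k$ has a smooth hull, then so does $Y$.*

*Proof.* The blow-up of $I$ is dominated by a sequence of blow-ups of intersections of two invariant divisors [Gow05]. Apply Proposition 2.3 to each derived base change. ∎

## 3. Taylor expansions on regular local rings

We work in Basic setup II. Fix a non-generic point $\sigma\in X$, with prime ideal $\mathfrak p$, local ring $(R_\sigma,\mathfrak m)$ and residue characteristic $p\ge0$.

**3.1. Coordinates.** Choose $x_1,\dots,x_d\in R$ such that $x_{d_0+1},\dots,x_d$ lift a separating transcendence basis of the residue field over its prime field, and such that one of the following holds.

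- **(U)** Either $p=0$ or $p\notin\mathfrak m^2$. The elements $x_1,\dots,x_{d_0}$, together with $x_0=p$ if $p>0$, form a regular system of parameters. Then $R_\sigma$ is essentially étale over $\mathbb Z[x_1,\dots,x_d]$. We put $b=1$.
- **(R)** We have $p>0$ and $p\in\mathfrak m^2$, and $x_1,\dots,x_{d_0}$ form a regular system of parameters. Then $R_\sigma$ is unramified over $\mathbb Z[x_1,\dots,x_d]$. So $R_\sigma=\tilde R/(F)$ for an essentially étale local algebra $\tilde R$, with
$$F=p-\sum_{k,l\le d_0}x_kx_lg_{kl}.$$
We choose $b\in R\setminus\mathfrak p$ such that all $bg_{kl}$ and $bx_j\partial_jg_{kl}$ have images in $R$.

We call the members of the regular system the *parameters*.

**3.2. Points and radii.** A *point* is a homomorphism $\rho\colon R_\sigma\to L$ to a valued field $(L,v)$, with valuation ring $V$ and divisible value group $\Gamma$. We require that $\rho(R)\subset V$, that $\rho(\mathfrak m)\subset\mathfrak m_V$, and that the multiples of
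$$\eta:=\min\{v(x_i):x_i\text{ a parameter}\}-v(b)\in\Gamma$$
be cofinal in $\Gamma$. Let $\Gamma_0$ be the convex subgroup generated by $v(R_\sigma^\times)$. Since $\mathfrak mR_\sigma^\times=\mathfrak m$, we have $\eta>\Gamma_0$.

Let $\mathcal Z$ be the space of valuations $v$ of $K$ with $v(R)\ge0$ and $v(\mathfrak m)>0$, with the Zariski topology. Each $v\in\mathcal Z$ gives a point: extend $v$ to $\overline K$, and divide the valuation ring by the prime of elements whose value exceeds all multiples of $\eta$. We write such values as $\infty$, and denote by $\Gamma_v$ the value group of this point. A function $v\mapsto\psi(v)\in\Gamma_v$ is *piecewise linear* if it is locally of the form $v(a)/n$ with $a\in K^\times$.

A *radius* is a tuple $\epsilon\in\Gamma^d$ such that
$$\epsilon_i\ge0\ \text{ for all }i,\qquad\epsilon_j\ge\eta\ \text{ for }j>d_0,\qquad\max\epsilon-\min\epsilon\le\eta.$$
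Put $r_i=v(x_i)+\epsilon_i$ and $\bar\epsilon=\max(\eta,\min\epsilon)$. Give $L[z_1,\dots,z_d]$ the Gauss valuation in which $z_i$ has value $r_i$, omitting $z_i$ if $\rho(x_i)=0$. A congruence *modulo* $\gamma$ means that the difference has value at least $\gamma$.

**Proposition 3.3.** *For each point and radius, there are a valuation $w=w_\epsilon\colon R_\sigma\to\Gamma\cup\{\infty\}$ and polynomials $\theta(f)=\theta_\epsilon(f)\in L[z]$ of Gauss value $w(f)$, well defined modulo $w(f)+\eta$. They are compatible with extension and coarsening of $v$, and have the following properties.*

(i) *$\theta(fg)\equiv\theta(f)\theta(g)$ modulo $w(fg)+\eta$, and $\theta(f+g)\equiv\theta(f)+\theta(g)$ modulo $\min(w(f),w(g))+\eta$. Moreover $\theta(x_i)=\rho(x_i)+z_i$, and the constant term of $\theta(f)$ is $\rho(f)$. In particular $w\le v$.*

(ii) *$\theta(f)\equiv\rho(f)$ modulo $\min(w(f)+\eta,\ \bar\epsilon-\eta/4)$.*

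(iii) *If $\epsilon\le\epsilon'$, then $\theta_{\epsilon'}(f)\equiv\theta_\epsilon(f)$ modulo $w_\epsilon(f)+\eta$, for the Gauss valuation of radius $\epsilon'$.*

(iv) *For each $f$ and $\alpha$, there are $a,a'\in R$ with $w(a')<\infty$ and*
$$\theta(a')\,\partial^\alpha\theta(f)\equiv\theta(a)\quad\text{modulo }\ w(a')+w(f)-\alpha\cdot r+\eta.$$

(v) *If $\epsilon$ is piecewise linear on $\mathcal Z$ and $n\ge0$, then locally on $\mathcal Z$ one polynomial in $K[z]$ represents $\theta(f)$ modulo $\min(w(f)+\eta,n\eta)$.*

*Proof.* In case (U), use the Taylor series $\sum\rho(\partial^\alpha f)z^\alpha$. Its coefficients have values above $-\eta/4$, and $r_i\ge\bar\epsilon$ modulo $\Gamma_0$. All assertions follow. We now treat case (R).

**Step 1: deforming $V$.** Let $\tilde L$ be the free abelian group on symbols $[a]$ for $a\in L^\times$, and put $[0]=0$. We call the elements of $\tilde L$ monomials. Let $\Lambda$ be the monoid algebra of the monomials of value $\ge0$, and let $J=\ker(\Lambda\to V)$. Write $(\gamma)$ for the ideal generated by a monomial of value $\gamma$.

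Choose monomials $e_i$ of value $\epsilon_i$ for $i\ge1$, a monomial $e$ of value $\min\epsilon$, and a monomial $e_0$ of value $\min\epsilon+\eta$. Every $e_i$ divides $e_0$. Let $\mathbb B$ be the $(\eta)$-adic completion of $\Lambda[J/e_0][\xi_1,\dots,\xi_d]$, again omitting $\xi_i$ if $\rho(x_i)=0$. Let $\mathbb B_0$ be its localization at the monomials with value in $\Gamma_0$. This ring is again $(\eta)$-adically complete. By étaleness,
$$x_i\longmapsto[\rho x_i](1+e_i\xi_i)$$
extends uniquely to a map $\tilde R\to\mathbb B_0$ that is congruent to $\rho$ modulo $(\eta)$.

Modulo $e_0\mathbb B_0$ the ideal $J$ vanishes, and this map is the usual Taylor expansion. The variables $z_i$ with $i\le d_0$ vanish there, as do all terms of degree two. Hence, for $a\in\tilde R$,
$$a\equiv[\rho a]+\sum_{j>d_0}[\rho(x_j\partial_ja)]\,e_j\xi_j\pmod{e_0\mathbb B_0}.\tag{3.3.1}$$
Note that $e_0\mathbb B_0\subset e\mathbb B$. By the choice of $b$, we get $[\rho b]\,g_{kl}\equiv[\rho b][\rho g_{kl}]$ modulo $e\mathbb B$. Therefore
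$$F\equiv p-\sum[\rho x_k][\rho x_l][\rho g_{kl}]\pmod{(2\eta)e\,\mathbb B}.$$
The last sum differs from $[p]$ by an element of $(2\eta)J$. With $\nu=p-[p]\in J$, we conclude that
$$F/e_0\in\mathbb B\qquad\text{and}\qquad F/e_0\equiv\nu/e_0\pmod{(\eta)}.$$

**Step 2: definition of $w$ and $\theta$.** Put $\mathbb D=\mathbb B/(F/e_0)$, so that $R_\sigma$ maps to the corresponding localization $\mathbb D_0$. By Lemma A.1 (i), monomials are nonzerodivisors in $\mathbb D$. By Lemma A.1 (ii), for every $0<\gamma\le\eta$ the ring $\mathbb D/(\gamma)$ embeds in $(V/\gamma)[\tau,\xi]$, where $\tau=(\tau_a)_{a\in L^\times}$.

So each element of $\mathbb D_0$ is either divisible by all monomials, or divisible by a monomial of largest value. This value defines a valuation $w$.

Sending $J/e_0$ to zero defines $\mathrm{ev}\colon\mathbb D\to(V/\eta)[\xi]$. If $f=\pi a$ with $\pi$ a monomial of value $w(f)$, we put
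$$\theta(f)=\pi\cdot\mathrm{ev}(a),\qquad z_i=\rho(x_i)e_i\xi_i,$$
where monomials are read in $L$.

We must show that $\mathrm{ev}(a)$ has a unit coefficient. Define a map $\kappa$ from $\mathbb B$ to the completed polynomial ring $\mathbb B\langle\tau\rangle$ by
$$[c]\mapsto[c](1+e_0\tau_c),\qquad 1+e_i\xi_i\mapsto(1+e_i\xi_i)(1+e_0\tau_{\rho x_i})^{-1}.$$
It fixes the $x_i$, hence $\tilde R$, and so it passes to $\mathbb D$. It multiplies monomials by units congruent to $1$ modulo $(\eta)$. Thus $\kappa(a)\equiv a$ modulo $(\eta)$.

On the other hand, $\mathrm{ev}\circ\kappa$ is the embedding of Lemma A.1 (ii), followed by the translation $\xi_i\mapsto\xi_i-(e_0/e_i)\tau_{\rho x_i}$. It is therefore injective modulo every $0<\gamma\le\eta$. So $\mathrm{ev}(a)=\mathrm{ev}(\kappa a)$ has a unit coefficient.

The construction is functorial in $V$ and in $\epsilon$. This gives the compatibilities, (i) and (iii). Assertion (ii) follows from (3.3.1).

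**Step 3: the coefficients of $\theta(f)$ may be chosen in $k=\operatorname{Frac}\rho(R_\sigma)$.** Give the group algebra $L[\Gamma]=\bigoplus_\gamma Lt^\gamma$ the Gauss valuation with $v(t^\gamma)=\gamma$. The subfield $\operatorname{Frac}k[\Gamma]$ has value group $\Gamma$, so the construction applies to it.

By functoriality, each coefficient $c\in L$ is approximated, to the required precision, by a fraction $q_1/q_2$ with $q_1,q_2\in k[\Gamma]$. Choose $\gamma$ for which the term in $t^\gamma$ of $q_2$ has least value. Comparing these terms in $cq_2-q_1$ shows that $q_{1,\gamma}/q_{2,\gamma}\in k$ approximates $c$ equally well.

**Step 4: proof of (iv).** Let $L'$ be the fraction field of $\mathbb D_0/\{w=\infty\}$, with valuation $w$ and valuation ring $V'$. Then $\rho'\colon R_\sigma\to L'$ is a point with the same $\eta$, and $\mathbb D/(\eta)$ embeds in $V'/\eta$. We use primes for the objects attached to $\rho'$.

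For $c\in L^\times$, let $c'\in L'$ be the image of $[c]$. The rule $[c]\mapsto[c']$ sends $J$ into $J'+e_0\Lambda'$. There is a unique extension $\mathbb B\to\mathbb B'$ that is compatible with the $x_i$. It is integral on $\xi_i$ because $e_i\mid e_0$, and by étaleness it is compatible with $\tilde R$.

Composing with $\mathrm{ev}'$ gives the natural map on the coefficients of $\mathbb D/(\eta)$, and the substitution $z\mapsto z+z'$ on the variables. So the coefficient of $z'^\alpha$ in $\theta'(f)$ is the image of the $\alpha$-th derivative of $f=\pi a$, computed from $a\in\mathbb D/(\eta)$. By Step 3 it is congruent to some $\rho'(a_1)/\rho'(a_2)$. Clear the denominator to get an identity in $\mathbb D/(\eta)$, and apply $\mathrm{ev}$. This is (iv).

**Step 5: proof of (v).** Modulo a large multiple of $\eta$, the étale lift of Step 1, the equality $f=\pi a$ and the value of $\mathrm{ev}(a)$ are expressed by finitely many identities. These involve finitely many monomials and finitely many $j\in J$. The inverted monomials may be taken of the form $[\rho u]$ with $u\in R_\sigma^\times$.

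Lift the entries of these monomials to $\overline K$. The identities remain valid at every valuation of $\overline K$ for which the monomials stay integral and the $j$ have value at least a large fixed multiple of $\eta$. These are open conditions, and restriction of valuations from $\overline K$ to $K$ is an open map. Together with Step 3, this proves (v). ∎

**3.4. Slopes.** Write $\mathrm{in}(f)$ for the initial form of $\theta(f)$ with respect to the Gauss valuation. Let one entry of $\epsilon$ vary through an interval of length $\eta$, with parameter $s$, and write $z$ for the corresponding variable.

By Proposition 3.3 (iii), the function $s\mapsto w_s(f)$ is either always infinite, or nondecreasing, concave and piecewise linear with integer slopes. Indeed, if $\mathrm{in}_s(f)$ has degree $n$ in $z$, then the polynomial $\theta_s(f)$ computes this function on the next interval of length $\eta/(n+1)$. The slope just after $s$ is the order of $\mathrm{in}_s(f)$ in $z$. The slope just before $s$ is its degree in $z$.

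**3.5. Stable radii.** Let $T_\epsilon$ be the localization of $R_\sigma$ at the elements with constant nonzero initial form. The maps $w$ and $\theta$ extend to $T_\epsilon$, with $\theta$ taking values in the analogous localization of $L[z]$.

For $0<\delta\le\eta$, call $f\in T_\epsilon$ *$\delta$-differentiable* if for every $\alpha$ there is an $f_\alpha\in T_\epsilon$ with
$$\partial^\alpha\theta(f)\equiv\theta(f_\alpha)\quad\text{modulo }\ w(f)-\alpha\cdot r+\delta.$$
This property passes to products, to inverses of units, and to sums whose terms all have value at least that of the sum. The radius is *stable* if every $f$ is $\eta$-differentiable.

If $\epsilon$ is stable and $\epsilon\le\epsilon'$, then by Proposition 3.3 (iii) the same elements $f_\alpha$ satisfy
$$\partial^\alpha\theta_{\epsilon'}(f)\equiv\theta_{\epsilon'}(f_\alpha)\quad\text{modulo }\ w_\epsilon(f)-\alpha\cdot r'+\eta.\tag{3.5.1}$$
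Thus precision is lost when $w(f)$ grows. The next lemma restores it.

**Lemma 3.6.** *If every element of $R_\sigma$ is $\eta/2$-differentiable, then the radius is stable.*

*Proof.* Let $\mathcal C$ be the direct sum, over $\gamma\in\Gamma$, of the elements of the localized polynomial ring of value $\ge\gamma$, taken modulo $\gamma+\eta/2$. Let $\mathcal B\subset\mathcal C$ be the graded subring coming from $T_\epsilon$. By assumption, $\mathcal B$ is stable under all $\partial^\beta$.

Given $f\in R_\sigma$ and $\alpha$, choose an approximation $a/u\in T_\epsilon$ of $\partial^\alpha\theta(f)$ to precision $\eta/2$. The polynomial $\theta(u)\partial^\alpha\theta(f)-\theta(a)$ defines a class $q\in\mathcal C$ in degree $w(u)+w(f)-\alpha\cdot r+\eta/2$. It suffices to show that $q\in\mathcal B$.

By Proposition 3.3 (iv), we have $a'q\in\mathcal B$ for some $a'$ placed in degree $w(a')$. Since $q$ is a polynomial, it has finitely many nonzero derivatives. So the ideal
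$$\mathfrak a=\{c\in\mathcal B:\ c\,\partial^\beta q\in\mathcal B\text{ for all }\beta\}$$
contains a power of $a'$. By the Leibniz rule, $\mathfrak a$ is stable under all $\partial^\beta$. A highest derivative of this power has constant nonzero initial form, so it is a unit of $\mathcal B$. Hence $1\in\mathfrak a$. ∎

**Lemma 3.7.** *Let the radius be stable, let $z$ be one of the variables, and let $0<\delta\le\eta$. Suppose that, modulo $w(f)+\delta$,*
$$\theta(f)\equiv cz^m+(\text{terms of degree}<m\text{ in }z),\qquad c\in L,\quad w(cz^m)=w(f).$$
*Then for every $g\in T_\epsilon$ and every $n$, we can write $g=qf+h$ in $T_\epsilon$ with $w(qf),w(h)\ge w(g)$, where either $\mathrm{in}(h)$ has degree $<m$ in $z$, or $w(h)\ge w(g)+n\delta$.*

*Proof.* We may assume $g\in R_\sigma$. Let $f_k,g_k\in T_\epsilon$ represent the $k$-th derivatives in $z$. Then $f_m$ is a unit. Divide $\sum_kg_k\mathsf Z^k$ by $\sum_{k\le m}f_k\mathsf Z^k$ in $T_\epsilon[\mathsf Z]$, and let $q$ be the constant term of the quotient.

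Give $\mathsf Z$ the value of $z$. The leading term of the divisor has least value, so $w(qf)\ge w(g)$. After applying $\theta$, this division becomes the division of $\theta(g)(z+\mathsf Z)$ by $\theta(f)(z+\mathsf Z)$, to relative precision $\delta$. Euclidean division commutes with translation. So $\theta(g-qf)$ has degree $<m$ in $z$ modulo $w(g)+\delta$.

If $w(g-qf)<w(g)+\delta$, we are done. Otherwise we repeat the argument with $g-qf$, at most $n$ times in all. ∎

## 4. Admissible models and monomial blow-ups

**4.1. Models.** A *model* is a cofiltered limit of blow-ups of $X$, taken in locally ringed spaces. We say that it has a smooth hull if some blow-up that it dominates has one. So a cofiltered limit of models has a smooth hull if and only if one of its terms does.

Let $\Sigma\subset X$ be a set of non-generic points that is stable under specialization. A finitely generated ideal, or a Cartier divisor, on a model is *$\Sigma$-admissible* if it is supported over $\Sigma$. Let $Y_\Sigma$ be the limit of all $\Sigma$-admissible blow-ups of $X$. Composites of admissible blow-ups are admissible [RG71], so all $\Sigma$-admissible ideals on $Y_\Sigma$ are invertible.

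**4.2. Adding one point.** Let $\sigma$ be a non-generic closed point of $X\setminus\Sigma$, and put $\Sigma'=\Sigma\cup\{\sigma\}$. From now on *admissible* means $\Sigma'$-admissible.

For $u\in R\setminus\mathfrak p$, the ideal $(u)+\mathfrak p$ is $\Sigma$-admissible. So at each $y\in Y_\Sigma$, either $\mathfrak p\subset u\mathfrak m_y$ or $u\in\mathfrak p\mathcal O_y$. Let $H_0$ be the closed set where the first alternative holds for all $u$. As in [Tem11], we have the following.

(a) If $y\in H_0$, then $\mathfrak m\subset\mathcal O_y\subset R_\sigma$. The invertibility of the ideals $(u,u')+\mathfrak p$ shows that $\mathcal O_y/\mathfrak m$ is a valuation ring of the residue field of $\sigma$.

(b) If $y\notin H_0$, then every admissible ideal $I\subset R$ agrees at $y$ with a $\Sigma$-admissible one. Indeed, $I\supset\mathfrak p^nI_0$ for some $\Sigma$-admissible $I_0$, and we may take $I+u^nI_0$.

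Let $Y$ be a model between $Y_\Sigma$ and $Y_{\Sigma'}$, and let $H$ be the preimage of $H_0$. By (b), admissible ideals on $Y$ are invertible off $H$. The space $\mathcal Z$ is the preimage of $H$ in the Riemann–Zariski space, so it is quasi-compact.

**4.3. Monomial ideals.** Let $\mathcal D$ be a group of admissible Cartier divisors on $Y$ that is closed under sums of the corresponding fractional ideals and contains the $\Sigma$-admissible divisors of $Y_\Sigma$. It is lattice ordered, and its germs at each point are totally ordered. For nonzero $f_1,\dots,f_n\in R$, put
$$\mathcal Q=\operatorname*{colim}_{D_i}\ \mathcal D^+\oplus\bigoplus_i\mathbb N\,(\operatorname{div}f_i-D_i),$$
where $D_i\in\mathcal D$ runs over the divisors with $D_i\le\operatorname{div}f_i$. Let $\mathfrak q\subset\mathcal Q$ be the ideal of elements of positive degree in the $f_i$. Let $\mathcal Q_y$ be the localization of $\mathcal Q$ at the divisors that miss $y$.

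The positive cone $\mathcal D^+$ is a filtered colimit of monoids $\mathbb N^k$ [EHS80], and hence so is $\mathcal Q$. A graded $\mathbb Z[\mathcal Q]$-module has a derived pullback to $Y$, under which the free module of degree $D$ becomes $\mathcal O(-D)$. The pullback of $\mathbb Z[\mathcal Q]/\mathfrak q$ is the colimit $\mathcal K$ of the Koszul complexes on the $f_i/D_i$.

**Proposition 4.4.** *Let $I\subset\mathcal Q$ be a finitely generated ideal, and let $\mathcal I$ be an admissible ideal that equals $I\mathcal O_Y$ on a neighbourhood $N$ of $H$. Assume that at every $y\in H$:*

(i) *$\mathcal K_y$ is a module in degree zero, on which the equations of divisors in $\mathcal D^+$ are nonzerodivisors;*

(ii) *either $n=1$, or $I\mathcal Q_y$ contains a power of $\mathfrak q$.*

*If $\mathrm{Bl}_{\mathcal I}Y$ has a smooth hull, then so does $Y$.*

*Proof.* We first show that at every $y\in N$, the derived pullback of each power $I^l$ is $I^l\mathcal O_y$.

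Let $y\in H$. Call a graded $\mathbb Z[\mathcal Q_y]$-module *transversal* if its derived pullback is concentrated in degree zero. This class is closed under extensions and filtered colimits. The module $\mathbb Z[\mathcal Q_y]/(I^l+\mathfrak q^k)$ is filtered by monomial subquotients of $\mathbb Z[\mathcal D]$ on which $\mathfrak q$ acts as zero. These are transversal by (i).

If $n=1$ and $k$ is large, then $\mathfrak q^k$ and $I^l\cap\mathfrak q^k$ are generated by monomials of degree $k$ in $f_1$, which are totally ordered by divisibility. So both are filtered unions of principal ideals, and their quotient is transversal because $\mathcal O_y$ is a domain. In both cases of (ii), it follows that $\mathbb Z[\mathcal Q_y]/I^l$ is transversal, as required.

Let $y\in N\setminus H$. We show that $I\mathcal Q_y$ is principal. This is clear if $\mathcal I_y$ is the unit ideal. Otherwise, by 4.2 (b), there are $\Sigma$-admissible ideals $I_0$ that lie in an arbitrarily high power of any given admissible ideal at $y$. Put $D_i=\operatorname{div}(I_0+(f_i))$. For each $i$, either $\operatorname{div}f_i-D_i$ is invertible in $\mathcal Q_y$, or $D_i=\operatorname{div}I_0$ at $y$. For $I_0$ small enough, each generator of $I$ therefore either comes from $\mathcal D$, or is a multiple of an element of $\mathcal D$ that lies in $\mathfrak m_y\mathcal I_y$. The least generator of the first kind divides all the others.

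Now write $Y=\lim Y_j$, and write $\mathcal Q$ as a filtered colimit of monoids $\mathbb N^k$. We obtain a cofiltered system of derived schemes
$$T=Y_j\times^L_{\mathcal A^k}\mathrm{Bl}_I\,\mathcal A^k,$$
each of which receives the classical blow-up $T^\circ$ of $Y_j$ in $I\mathcal O$. Let $\mathrm{Bl}_{\mathcal I}Y\to U$ be a smooth hull. Let $\mathscr M$ be the sheaf of spaces on $Y$ that is the colimit of the sheaves of $S$-morphisms $T\to U$. Define $\mathscr M^\circ$ in the same way from the $T^\circ$.

Since $U$ is smooth, morphisms to $U$ commute with filtered colimits of derived rings. By the first part of the proof, $\mathscr M\to\mathscr M^\circ$ is an equivalence on stalks over $N$. As $Y$ is a spectral space of finite dimension, it is an equivalence over $N$ [CM21, §3].

The hull thus gives a section of $\mathscr M$ over $N$. It also gives one over $Y\setminus H$, where $\mathrm{Bl}_{\mathcal I}Y=Y$. These sections agree on $N\setminus H$, so they glue. A global section comes from a finite level, so some $T$ has a smooth hull. Corollary 2.4 gives one for $Y_j$. ∎

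## 5. Key polynomials

We keep the notation of §§3–4. The aim of this section is the following result.

**Theorem 5.1.** *If $Y_{\Sigma'}$ has a smooth hull, then so does $Y_\Sigma$.*

**5.2. Stages.** For $v\in\mathcal Z$ and a radius $\epsilon$, put
$$A(v,\epsilon)=\{f/g:\ f,g\in R,\ \ w_\epsilon(f)\ge w_\epsilon(g)=v(g)<\infty\}.$$
This ring consists of the elements with $w_\epsilon\ge0$ in a localization of $R$. So it is normal. It is local, it is dominated by the valuation ring of $v$, and it increases with $\epsilon$.

Start with the radius whose first $d_0$ entries are $0$ and whose other entries are $\eta$. Then repeatedly increase a smallest entry by $\eta$. We call one such increase a *round*. Within a round, we index the radii by the increment $s\in[0,\eta]$. We write $z$ for the variable concerned, $z'$ for the others, and $\alpha=(k,\beta)$ for exponents. Degrees are degrees in $z$.

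For a model $Y$ between $Y_\Sigma$ and $Y_{\Sigma'}$, let $\mathcal D(Y)$ be the group of admissible Cartier divisors. They define functions on $\mathcal Z$. If $v$ has centre $y$, let $\Gamma_y\subset\Gamma_v$ be the group of their values at $v$.

A *stage* is a pair $(Y,\mathcal E)$. We require that $\eta$ come from $\mathcal D(Y)$, and that $\mathcal E$ be a nonempty set of functions $0\le t\le\eta$ that come from $\mathcal D(Y)\otimes\mathbb Q$, closed under maxima. For every $v\in\mathcal Z$, with centre $y$, we require:

- **(S1)** $\mathcal O_y=\bigcup_{t\in\mathcal E}A(v,t)$;
- **(S2)** for a cofinal set of $t\in\mathcal E$, the finite values of $w_t$ lie in $\Gamma_y$;
- **(S3)** every $s\in\Gamma_v$ with $0\le s\le t(v)$ for some $t\in\mathcal E$ is stable.

Stages are ordered by domination and inclusion. The limit of a chain of stages is a stage.

**Lemma 5.3.** *Let $(Y,\mathcal E)$ be a stage. Assertions (i)–(iii) use only (S1).*

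(i) *$\mathcal D(Y)$ is closed under sums of fractional ideals, and the germ at $y\in H$ of a divisor is determined by its value.*

(ii) *A piecewise linear $\psi$ with $\psi(v)\in\Gamma_y\otimes\mathbb Q$ for all $v$ comes from $\mathcal D(Y)\otimes\mathbb Q$.*

(iii) *For such a $\psi$, a $v_0\in\mathcal Z$ with centre $y_0$, and a $\gamma\in\Gamma_{y_0}$ with $\gamma\le\psi(v_0)$, there is a $D\in\mathcal D(Y)$ with $D\le\psi$ and $D(v_0)=\gamma$.*

(iv) *For $t\in\mathcal E$, all finite values of $w_t$ lie in $\Gamma_y\otimes\mathbb Q$.*

*Proof.* (i) An equation $a$ of an admissible divisor at $y$ is a unit in $\mathcal O_y[1/\eta]$. Since $w_t\le v$ on this ring, $w_t(a)=v(a)$ for large $t$. So $a$ or $a^{-1}$ lies in $\mathcal O_y$, according to the sign of $v(a)$. Off $H$, use 4.2 (b).

(ii) The ring $\mathcal O_y$ is normal, so the fibre of $\mathcal Z$ over $y$ is connected by Zariski's connectedness theorem. The loci where $\psi$ equals a given element of $\mathcal D(Y)\otimes\mathbb Q$ are open. Hence $\psi$ equals one such element on the whole fibre, and so over a neighbourhood of $y$ in $H$.

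By quasi-compactness, a multiple of $\psi$ is given by finitely many divisors $D_i$ on opens $N_i$ covering $H$. The locus in $N_i\cap N_j$ where $D_i\neq D_j$ is constructible. It contains no generization of a point of $H$, because such generizations lie either in $H$ or over $X\setminus\Sigma'$. So the $D_i$ glue on a neighbourhood of $H$. Extend the result to an admissible fractional ideal on $Y$. This ideal is invertible by 4.2 (b).

(iii) Choose $D_0$ with $D_0(v_0)=\gamma$, and put $D=D_0+n\min(0,\psi-D_0)$, where $n$ is a common denominator.

(iv) If $z^\alpha$ occurs in $\mathrm{in}_t(g)$, then $w_t(g)=v(g_\alpha)+\alpha\cdot r$ and $v(g_\alpha)=w_t(g_\alpha)$. This last value does not change when $t$ grows, so it lies in $\Gamma_y$ by (S2). The same holds for the finite $v(x_i)$. ∎

**Lemma 5.4.** *There is a stage $(Y,\{0\})$ of the first round such that $Y_\Sigma$ has a smooth hull if $Y$ has one.*

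*Proof.* Apply 4.3 to $Y_\Sigma$, its $\Sigma$-admissible divisors, and the parameters. Let $I\subset\mathcal Q$ be a finitely generated ideal that contains a power of each parameter. Then $I\mathcal O$ contains some $\mathfrak p^l$ along $H_0$, and we put $\mathcal I=I\mathcal O+\mathfrak p^l$.

By 4.2 (a), at $y\in H_0$ the complex $\mathcal K_y$ is the Koszul complex of the parameters on $R_\sigma$, with $\mathcal O_y$ in place of $R_\sigma$ in degree zero. So it is the valuation ring $\mathcal O_y/\mathfrak m$. Also $I\mathcal Q_y$ contains a power of $\mathfrak q$. Thus Proposition 4.4 applies. Let $Y$ be the limit of the blow-ups of all these $\mathcal I$.

Call $ux^\alpha$ a *term* if $u\in R_\sigma^\times$ and $x^\alpha$ is a product of parameters. The local ring of $Y$ at the centre of $v$ is a localization of the ring generated by the ratios $a/a'$ of terms with $v(a)\ge v(a')$ and $v(a')<\infty$. The finite values of terms lie in $\Gamma_y$.

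Every $f\in R_\sigma$ is a finite sum of terms with distinct exponents [CP19, Proposition 2.1]. By Proposition 3.3 (ii), $\theta(u)\equiv\rho(u)$ modulo $v(u)+\eta/2$. Since $\epsilon_i=0$ for $i\le d_0$, the initial forms of the terms of least value are linearly independent. (In case (U), terms that differ only in the exponent of $p$ have different values.)

So $w(f)$ is the least value of a term of $f$. This gives (S1) and (S2). Terms are $\eta/2$-differentiable, hence so is $f$, and Lemma 3.6 gives (S3). ∎

At a stage $(Y,\mathcal E)$, call an element $f$ *active at $v$* if $w_t(f)<w_\eta(f)$ for all $t\in\mathcal E$. Here $f$ may lie in $R$ or in some $T_t$, and multiplying by a unit of $T_t$ does not affect activity.

**Proposition 5.5.** *If some element is active at some $v\in\mathcal Z$, then there is a strictly larger stage $(Y',\mathcal E')$ such that $Y$ has a smooth hull if $Y'$ has one.*

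*Proof.* **Step 1: the least degree.** For $v\in\mathcal Z$, put
$$\Delta_v=\{\delta\in\Gamma_v:\ \text{for each }t\in\mathcal E\text{ there is a }t'\in\mathcal E\text{ with }t'(v)\ge t(v)+|\delta|\}.$$
This is a convex subgroup that does not contain $\eta$. Call $v$ *reduced* if $\Delta_v=0$. Equivalently, for every $\delta>0$ there is a $t\in\mathcal E$ such that $t+\delta$ exceeds all of $\mathcal E$ at $v$.

The coarsening $\bar v\in\mathcal Z$ of $v$ by $\Delta_v$ is reduced. If $s$ exceeds all of $\mathcal E$ at $v$, then it also does so at $\bar v$. By 3.4, it follows that $v$ and $\bar v$ have the same active elements.

Let $m\ge1$ be the least degree of $\mathrm{in}_t(f)$, taken over all reduced $v$, all $t\in\mathcal E$ and all $f$ active at $v$.

**Step 2: the key polynomial.** Let $v_0,t_0,f$ realize $m$. In this step we work at $v_0$. Increasing $t_0$ preserves the degree $m$. So we may assume that $t_0$ is the maximum of $\mathcal E$ if there is one, and in any case that $m(t-t_0)<\eta/2$ for all $t\in\mathcal E$.

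Let $\beta$ be a maximal exponent of $z'$ in $\mathrm{in}_{t_0}(f)$. The initial form of $f_{(0,\beta)}$ is a polynomial in $z$ alone, divisible by $z$ and of degree at most $m$. This element is active. That is clear if $t_0$ is the maximum. Otherwise, (3.5.1) shows that its value grows at least as much as that of $f$, so that its slope is $m$ throughout $\mathcal E$ above $t_0$.

Replace $f$ by a numerator of $f_{(0,\beta)}$. We may thus assume that $f\in R$, and that $\mathrm{in}_{t_0}(f)$ is a polynomial of degree $m$ in $z$ alone.

**Step 3: the centre.** For $t_1\ge t_0$ in $\mathcal E$ and integers $n,N\ge1$, define functions on $\mathcal Z$, all computed at the radius $t_1$:
$$\ell=w(f),\qquad\lambda_\alpha=w(\partial^\alpha\theta f)+\alpha\cdot r,\qquad\delta=\min\Big(\eta,\ \min_{\alpha\succ(m,0)}\lambda_\alpha-\ell\Big),$$
$$\chi=\min\Big(n\eta,\ \ \ell+\eta,\ \ \ell+N\delta,\ \ \min_{\alpha=(k,\beta)\ne0}\big(\lambda_\alpha+k(\eta-t_1)\big)\Big).$$
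Here $\alpha\succ(m,0)$ means that $k\ge m$ and $\alpha\neq(m,0)$. Where $\ell=\infty$, we read $\chi=n\eta$. By Proposition 3.3 (v) and Lemma 5.3 (iv), the function $\chi\ge0$ satisfies the hypothesis of Lemma 5.3 (ii).

We claim that $t_1,n,N$ can be chosen so that
$$\chi(v_0)\in\Gamma_{y_0}\qquad\text{and}\qquad\chi(v_0)>w_t(f)\ \text{ at }v_0,\text{ for all }t\in\mathcal E.\tag{5.5.1}$$
Take $n$ large. The last entry in $\chi$ is formed from the numbers $w_{t_1}(f_\alpha)+\alpha\cdot r(\eta)$, where $r(\eta)$ is $r$ at the end of the round. So the first condition holds if $t_1$ is as in (S2) and $N$ is sufficiently divisible.

If $t_0$ is the maximum at $v_0$, then $t_0<\eta$ because $f$ is active. The second condition then follows from the shape of $\mathrm{in}_{t_0}(f)$.

Suppose that there is no maximum. Then $\mathrm{in}_t(f)=cz^m$ for all $t\ge t_0$, and $\delta(v_0)$ has a positive lower bound independent of $t_1$. By (3.5.1), we may use the finitely many $f_\alpha\in T_{t_0}$ at all later radii in $\mathcal E$. Let $\alpha\neq0$.

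- If $f_\alpha$ is inactive, then for large $t_1$ and all $t\ge t_1$,
$$w_{t_1}(f_\alpha)+\alpha\cdot r(\eta)\ge w_t(f_\alpha)+\alpha\cdot r(t)\ge w_t(f).$$
- If $f_\alpha$ is active, then its initial forms have degree at least $m$, so they differ from $\partial^\alpha(cz^m)$. Hence $w_t(f_\alpha)+\alpha\cdot r(t)-w_t(f)$ is positive, and it is nondecreasing in $t$.

Since $v_0$ is reduced and $w_t(f)$ is strictly increasing, (5.5.1) holds for large $t_1$.

By Lemma 5.3 (iii), choose an effective $C\in\mathcal D(Y)$ with $C\le\chi$ and $C(v_0)=\chi(v_0)$. Let $Y'$ be the limit of the blow-ups of $Y$ in all the ideals
$$\sum_jD_j\cdot(f,C)^{n_j},\qquad D_j\in\mathcal D(Y)^+,\tag{5.5.2}$$
where divisors stand for their ideals.

**Step 4: the new radius.** Put $\mu=\min(C,v(f))$, which comes from $\mathcal D(Y')$. Let $t'(v)$ be the least $s\in[t_1,\eta]$ with $w_s(f)\ge\mu$.

Such an $s$ exists. Indeed, $C\le\ell+\eta$, and at the radius $\eta$ all nonconstant monomials of $\theta_{t_1}(f)$ have value at least $C$. The function $t'$ can be read off from $\theta_{t_1}(f)$, so it is piecewise linear. Let $\mathcal E'$ consist of $\mathcal E$ and the functions $\max(t,t')$ for $t\in\mathcal E$.

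Fix $v\in\mathcal Z$, with centres $y$ and $y'$. There are three cases.

1. We have $C\le w_t(f)$ for some $t\in\mathcal E$. Then $C$ divides $f$ at $y$.
2. We are not in the first case, and $f$ is inactive. Then $w_t(f)=w_\eta(f)<C$ for large $t$. This value comes from the constant term, so $w_t(f)=v(f)$. Hence $f$ defines an element of $\mathcal D(Y)$ at $y$, and divides $C$.
3. The element $f$ is active, and $C>w_t(f)$ for all $t\in\mathcal E$.

In the first two cases $\mathcal O_{y'}=\mathcal O_y$, and $t'(v)\le t(v)$ for some $t\in\mathcal E$. So (S1)–(S3) persist at $v$.

In the third case, $t'$ exceeds all of $\mathcal E$ at $v$, and $w_{t'}(f)=\mu$. This case occurs at $v_0$. The slope of $w_s(f)$ is at least $1$ on $[t_1,t']$, so $t'-t_1\le N\delta$. In particular $\delta\notin\Delta_v$.

**Step 5: expansion in powers of $f$.** Stay in the third case. Let $s\le t'$ exceed all of $\mathcal E$ at $v$, and let $g\in R$ have finite Gauss value. We claim that there are a $t\in\mathcal E$ and elements $h_j\in T_t$ such that
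$$g=\sum_jh_jf^j,\qquad\min_j\big(w_t(h_j)+j\,w_s(f)\big)=w_s(g).\tag{5.5.3}$$

Work first at $\bar v$ and at the radius $t_1$. There $\delta>0$, and $\mathrm{in}(f)$ has degree at least $m$. So $f$ satisfies the hypothesis of Lemma 3.7. Let $e$ be the degree of $\mathrm{in}(g)$. Repeated division gives
$$g=\sum_{j\le e}h_jf^j+h_{e+1}f^{e+1},$$
with all terms of value at least $w_{t_1}(g)$. For each $j\le e$, one of two things holds:

- the initial form of $h_j$ has degree $<m$, so that $h_j$ is inactive by the definition of $m$;
- we have $w_{t_1}(h_jf^j)>w_{t_1}(g)+eN\delta$.

At $\bar v$ we have $0<s-t_1\le N\delta$ and $w_s(g)\le w_{t_1}(g)+e(s-t_1)$. Hence the terms of the second kind, and the term with $j=e+1$, satisfy
$$w_{t_1}(h_j)+j\,w_s(f)>w_s(g).$$
These inequalities are strict, so they also hold at $v$.

Now work at $v$. Choose $t\ge t_1$ such that the inactive $h_j$ have $w_t(h_j)=w_\eta(h_j)$. Their initial forms at $s$ do not involve $z$, whereas $\mathrm{in}_s(f)$ does. So there is no cancellation among the corresponding terms. This proves (5.5.3), which remains true when $t$ is increased.

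**Step 6: $(Y',\mathcal E')$ is a stage.** We continue in the third case. Let $\varphi$ generate $(f,C)$ at $y'$. The ring $\mathcal O_{y'}$ is a localization of the $\mathcal O_y$-algebra generated by $f/\varphi$ and by the elements $D\varphi^j$ of nonnegative value, where $D\in\mathcal D(Y)$ and $j\in\mathbb Z$. Since $w_{t'}(f)=\mu=v(\varphi)=w_{t'}(\varphi)$, these generators lie in $A(v,t')$. So $\mathcal O_{y'}\subset A(v,t')$.

Conversely, apply (5.5.3) with $s=t'$ and with $t$ as in (S2). By (S1), each $h_j$ is divisible in $\mathcal O_y$ by a divisor of value $w_t(h_j)$, or by every divisor if this value is infinite. Hence $g$ is divisible in $\mathcal O_{y'}$ by some $D\varphi^j$ of value $w_{t'}(g)$. The quotient is a unit if $w_{t'}(g)=v(g)$. This proves (S1) and (S2).

For (S3), let $s$ be as in Step 5, and suppose first that $w_s(f)\le\ell+\eta/2$. By (3.5.1), $f$ is $\eta/2$-differentiable at $s$. By (3.5.1) for the $h_j$, together with (5.5.3) and the Leibniz rule, so is every $g$. By Lemma 3.6, the radius $s$ is stable.

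For the remaining $s$, start instead from the stable radius at which $f$ has value $\ell+\eta/2$. Since $\mu\le\ell+\eta$, the same argument applies.

Finally, we check in all three cases that $t'(v)\in\Gamma_{y'}\otimes\mathbb Q$. This is clear if $t'=t_1$ at $v$. Otherwise some $\alpha=(k,\beta)$ with $k\ge1$ occurs in $\mathrm{in}_{t'}(f)$, and $\mu=v(f_\alpha)+\alpha\cdot r(t')$. Here $v(f_\alpha)=w_{t'}(f_\alpha)$ lies in $\Gamma_{y'}$, and we can solve for $t'$. By Lemma 5.3 (ii), the function $t'$ comes from $\mathcal D(Y')\otimes\mathbb Q$. So $(Y',\mathcal E')$ is a stage, and it is strictly larger because of $v_0$.

**Step 7: descent.** Apply Proposition 4.4 to $\mathcal D(Y)$, the single element $f$, and the ideals (5.5.2). We must check that $\mathcal K_y=\mathcal O_y/\bigcup_D(f/D)$ is torsion-free for $y\in H$. So let $a=qf\in\mathcal O_y$ with $q\in\mathcal O_y[1/\eta]$.

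Choose $v$ with centre $y$, and a large $t$ as in (S2). Apply Lemma 5.3 (iii) to $\min(w_t(f),l\eta)$ with $l$ large. We obtain a divisor $D$ that divides $f$ along $H$, and whose value at $v$ is $w_t(f)$, or is as large as we wish if $w_t(f)=\infty$. After replacing $D$ by the divisor of the invertible ideal $(f,D)$, we have $D\le\operatorname{div}f$ everywhere. Then $w_t(qD)\ge0$, so $a=(qD)(f/D)$ lies in $(f/D)$. ∎

*Proof of Theorem 5.1.* Suppose that $Y_\Sigma$ has no smooth hull. By Lemma 5.4, the first round has a stage with no smooth hull. By Zorn's lemma, it is contained in a maximal such stage $(Y,\mathcal E)$. By Proposition 5.5, this stage has no active elements.

So for each $v$ and each $f$, we have $w_t(f)=w_\eta(f)$ for large $t$. Consequently $\mathcal O_y=A(v,\eta)$, the finite values of $w_\eta$ lie in $\Gamma_y$, and the radius $\eta$ is stable by (3.5.1). Thus $(Y,\{0\})$ is a stage of the next round, and we continue.

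The limit $Y_\infty$ over all rounds has no smooth hull. The radii tend to infinity, so by Proposition 3.3 (ii), its local ring at the centre of $v\in\mathcal Z$ contains every $f/g$ with $v(f)\ge v(g)$ and $v(g)<\infty$. (If $d=0$, there are no rounds and this already holds for the model of Lemma 5.4.) Hence every admissible ideal is invertible on $Y_\infty$. So $Y_\infty=Y_{\Sigma'}$, and $Y_{\Sigma'}$ has no smooth hull. ∎

## 6. Generically trivial torsors over regular local rings

**Theorem 6.1.** *Let $R$ be a regular local ring, or a regular semilocal domain essentially of finite type over $\mathbb Z$, and let $K$ be its fraction field. For every reductive $R$-group scheme $G$, every generically trivial $G$-torsor is trivial:*
$$\ker\big(H^1(R,G)\to H^1(K,G)\big)=\{*\}.$$

*Proof.* Let $E$ be a generically trivial torsor. By Theorem B and a limit argument, we may assume that $R$ is essentially of finite type over $\mathbb Z$.

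We first place ourselves in Basic setup II. Since $R$ is normal and semilocal, $G$ is isotrivial [SGA3, XXIV, §4.1]. Let $G_0$ be its split form. The pair $(G,E)$ is then given by a torsor under
$$\mathcal G=G_0\rtimes(G_0^{\rm ad}\rtimes\Pi),$$
where $\Pi$ is a finite group of pinned automorphisms. Embed $\mathcal G$ in $\mathrm{GL}_n$ over $\mathbb Z$. The quotient $\mathrm{GL}_n/\mathcal G$ is smooth and affine [Alp14, §9]. As $R$ is semilocal, our torsor is pulled back from an $R$-point of this quotient. So $R$ is a quotient of a semilocal ring $S$ of $(\mathrm{GL}_n/\mathcal G)\times\mathbb A^N$, and $G$ and $E$ are defined over $S$.

Let $\overline G$ be the compactification of Theorem C. The contracted product $\overline E=E\times^G\overline G$ is smooth over $S$. It is projective, because $E$ is isotrivial (see the proof of [Čes22b, Proposition 6.2.4]). The torsor $E$ is trivial over the dense open $E\subset\overline E$. A $K$-point of $E$ extends to a morphism from a blow-up of $X$ to $\overline E$. So this blow-up has a smooth hull.

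Suppose that $X=Y_\emptyset$ has no smooth hull. By Zorn's lemma, there is a maximal $\Sigma$ such that $Y_\Sigma$ has none. By the previous paragraph, $\Sigma$ omits some non-generic point. So $X\setminus\Sigma$ has a non-generic closed point $\sigma$, and Theorem 5.1 contradicts maximality.

Thus there is a smooth hull $X\to U$. Since $U$ is quasi-projective, this morphism factors through a semilocal ring of $U$. By Theorem A, the torsor $E$ is trivial over that ring, and hence over $R$. ∎

**Corollary 6.2.** *For $R$ and $G$ as in Theorem 6.1:*

(i) *the map $H^1(R,G)\to H^1(K,G)$ is injective;*

(ii) *a reductive $R$-group scheme $G'$ with $G'_K\simeq G_K$ is isomorphic to $G$;*

(iii) *$G$ is quasi-split if $G_K$ is.*

*Proof.* Assertion (i) follows by twisting. For (ii), the scheme of outer isomorphisms is a disjoint union of finite étale $R$-schemes, so its generic section extends over $R$. The isomorphisms above this section form a generically trivial $G^{\rm ad}$-torsor. For (iii), apply (ii) to the quasi-split inner form of $G$. ∎

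## Appendix A. Conormal modules of valuation rings

Let $V$ be a valuation ring with fraction field $L$ and divisible value group $\Gamma$. Let $\eta>0$ have cofinal multiples, and let $p$ be a prime with $v(p)\ge\eta$. Define $\tilde L$, $\Lambda$, $J$ and $\nu=p-[p]$ as in the proof of Proposition 3.3. Let $e_0$ be a monomial of value at least $\eta$. For $j\in\Lambda$, write $dj\in\bigoplus_aV\tau_a$ for its differential in the basis $\tau_a=d\log[a]$.

**Lemma A.1.** *For $0<\gamma\le\eta$:*

(i) *$\nu/e_0$ is a nonzerodivisor in $\Lambda[J/e_0]/(\gamma)$;*

(ii) *the rule $j/e_0\mapsto dj$ defines an injection $\Lambda[J/e_0]/((\gamma),\nu/e_0)\hookrightarrow(V/\gamma)[\tau]$.*

*Proof.* Let $W$ be the valuation ring of the completed algebraic closure of $L$, and let $A$ be the ring of Witt vectors of its tilt. The kernel of $A\to W$ is generated by the nonzerodivisor $\zeta=p-[p^\flat]$, and $L_{A/\mathbb Z}\otimes^L\mathbb F_p=0$ [BMS18, §3].

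Choose an $a^\flat$ for every $a\in L^\times$, and map $\Lambda$ to $A[T_a^{\pm1}]$ by $[a]\mapsto[a^\flat]T_a$. Then $J$ maps into the ideal $J_1=(\zeta,\ T_a-1)$, which is generated by a regular sequence. Put $M=W/\gamma$. We obtain
$$J/J^2\otimes_VM\longrightarrow J_1/J_1^2\otimes_WM=M\zeta\oplus\bigoplus_aM\tau_a.\tag{A.1.1}$$
Its second component is $d$, and it sends $\nu$ to $\zeta$. We claim that it is injective.

First, $\Omega_\Lambda\otimes M\to\tilde L\otimes M$ is injective. Indeed, $\Gamma$ is uniquely $p$-divisible, so $\tilde L\otimes M=\tilde L^0\otimes M$, where $\tilde L^0$ consists of the monomials of value zero. Every monomial in $\Lambda$ has the form $u\pi^p$ with $u\in\tilde L^0$ and $\pi\in\Lambda$. So $u\mapsto du/u$ defines a left inverse.

Hence an element of the kernel of (A.1.1) comes from $H_1(L_{V/\mathbb Z}\otimes^LM)$. By Theorem D, we have $H_2(L_{W/V}\otimes^LM)=0$, so this group injects into $H_1(L_{W/\mathbb Z}\otimes^LM)$. The latter injects into $J_1/J_1^2\otimes M$, because $L_{A[T^{\pm1}]/\mathbb Z}\otimes^LM$ is concentrated in degree zero. This proves the claim.

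The claim holds for all smaller $\gamma$ as well, and finitely presented $M$-modules are direct sums of modules $W/\gamma'$. So (A.1.1) is universally injective. The same is then true after dividing by $\nu$ and $\zeta$. Both maps therefore induce injections of symmetric algebras.

Now consider
$$\operatorname{Sym}(J/J^2\otimes V/\gamma)\twoheadrightarrow\Lambda[J/e_0]/(\gamma)\longrightarrow A[T^{\pm1}][J_1/e_0]/(\gamma)=M[\zeta/e_0,\tau].$$
Since $V\to W$ is faithfully flat, the composite is injective, so the second map is injective. It sends $\nu/e_0$ to the variable $\zeta/e_0$, which gives (i). The same argument modulo $\nu/e_0$ and $\zeta/e_0$ gives (ii). ∎
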